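\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\mcD{\mathcal{D}}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\mcH{\mathcal{H}}
\def\mcP{\mathcal{P}}
\def\mcR{\mathcal{R}}
\def\msA{\mathscr{A}}
\def\bX{\mathbb{X}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\dd{\mathbf{d}}
\def\Har{\mathrm{Har}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\head}[1]{\vspace{0.2cm}\noindent(\textbf{\emph{#1}}).}
\numberwithin{equation}{section}

\begin{document}
\title[Homogenization on Sierpinski carpets]{Stochastic homogenization and restoration of isotropy on generalized Sierpinski carpets}
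\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every generalized Sierpinski carpet, in every dimension, diffusion in a stationary uniformly elliptic medium converges to the Brownian motion of Barlow and Bass run at a constant speed. The medium need not have any symmetry. The convergence holds in probability, and almost surely under a finite range of dependence. The main tool is an ergodic theorem for the renormalization of energies. It also shows that a self-similar Dirichlet form with a sub-Gaussian heat kernel estimate is unique up to a constant, with no symmetry assumption on the form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}
This paper shows that Brownian motion on a generalized Sierpinski carpet is the only scaling limit of diffusions in stationary uniformly elliptic media. In $\R^d$ the effective conductivity of such a medium is a matrix. On a carpet it is always a single number.

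\head{Generalized Sierpinski carpets (GSC)} Let $d\geq2$, $k\geq3$, $\square=[0,1]^d$, $W_1\subsetneq\{0,\dots,k-1\}^d$ and $N=\#W_1$. Put $\Psi_i(x)=(x+i)/k$ for $i\in W_1$. Subsets of $\Z^d$ are regarded as nearest neighbor graphs, and a \emph{small box} is a product of $d$ sets, each consisting of one or two consecutive integers. We require:

\noindent\emph{(Symmetry).} $\bigcup_i\Psi_i\square$ is preserved by all isometries of $\square$.

\noindent\emph{(Connectivity).} $W_1$ is connected.

\noindent\emph{(Non-diagonality).} The intersection of $W_1$ with any small box is connected or empty.

\noindent\emph{(Borders included).} $\bigcup_i\Psi_i\square$ contains the edges of $\square$.

The non-empty compact set $K=\bigcup_i\Psi_iK$ is a GSC. The standard carpet and the Menger sponge are examples. Let $\mu$ be the normalized Hausdorff measure on $K$, of dimension $d_H=\log N/\log k$.

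\head{The standard form} By \cite{BB1,BB2,BBKT,H,KZ} (see \cite{Ka} for a summary, and \cite{M2} for a recent analytic construction), there is a conservative, strongly local, regular Dirichlet form $(\mcE,\mcF)$ on $L^2(K,\mu)$ which is invariant under the isometries of $\square$ and self-similar:
\begin{equation}\label{eqss}
\mcF\cap C(K)=\{f\in C(K):f\circ\Psi_i\in\mcF\ \forall i\},\qquad \mcE(f)=\rho^{-1}\sum_{i\in W_1}\mcE(f\circ\Psi_i).
\end{equation}
Its heat kernel satisfies, for $0<t\leq1$,
\begin{equation}\label{eqhk}
\frac{c_1}{t^{d_H/d_W}}e^{-c_2(|x-y|^{d_W}/t)^{\frac1{d_W-1}}}\leq p_t(x,y)\leq\frac{c_3}{t^{d_H/d_W}}e^{-c_4(|x-y|^{d_W}/t)^{\frac1{d_W-1}}},
\end{equation}
where $d_W\geq2$ and $\rho=k^{d_H-d_W}$. Summing translates of $\mcE$ and $\mu$ over the unit cells of $K_\infty=\bigcup_nk^nK$ gives the \emph{Brownian motion} $X$ on $K_\infty$.

\head{Stationary media} For $w\in W_n:=W_1^n$, write $\Psi_w=\Psi_{w_1}\circ\cdots\circ\Psi_{w_n}$, and define $z_w\in\Z^d$ by $\Psi_w(x)=k^{-n}(x+z_w)$. The \emph{pre-carpets} are $\mcP_n=\bigcup_{w\in W_n}(z_w+\square)$ and $\mcP=\bigcup_n\mcP_n$.

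Let $(\tau_z)_{z\in\Z^d}$ be a measure preserving action on a probability space $(\Omega,\mathbb P)$. A \emph{stationary medium} is a jointly measurable field $a(x,\omega)$, $x\in\R^d$, of symmetric $d\times d$ matrices such that, for some constant $\kappa\geq1$,
\[\kappa^{-1}I\leq a\leq\kappa I,\qquad a(x+z,\omega)=a(x,\tau_z\omega),\quad\forall z\in\Z^d.\]
Constant matrices and $\Z^d$-periodic fields are special cases. Let $X^\omega$ be the reflected diffusion on $\mcP$ associated with $\int_\mcP\nabla u\cdot a\nabla u\,dx$ on $L^2(\mcP,dx)$. For $1\leq o\leq d$, define the face-to-face resistance
\[R_{n,o}(\omega)^{-1}=\min\Big\{\int_{\mcP_n}\nabla u\cdot a\nabla u\,dx:\ u\in H^1(\mcP_n),\ u|_{\{x_o=0\}}=0,\ u|_{\{x_o=k^n\}}=1\Big\}.\]
Let $R_K$ be the resistance between two opposite faces of $K$ with respect to $\mcE$.\vspace{0.2cm}

In $\R^d$, the homogenization of stationary media goes back to Kozlov \cite{Ko} and Papanicolaou--Varadhan \cite{PV}. On finitely ramified fractals it was studied by Kumagai--Kusuoka \cite{KK} and Kumagai \cite{Ku}, and recently for $p$-energies in \cite{CJQ}. There, renormalization acts on a finite dimensional cone.

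Carpets admit no such reduction. For the standard planar carpet and a constant diagonal matrix $a$, Barlow, Hattori, Hattori and Watanabe \cite{BHHW} proved that $R_{n,1}/R_{n,2}$ is eventually bounded independently of $a$, and conjectured that it tends to $1$. Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} proved the uniqueness of a form invariant under all local isometries. Cao and Chen \cite{CC} proved the convergence of the rescaled resistances and diffusions on any GSC for $a=I$. They also announced a study of stochastic homogenization, which we have not seen. Recently Cao, Chen and Qiu \cite{CCQ} proved the conjecture of \cite{BHHW}, together with the convergence of the diffusions, through a uniqueness theorem for reflection symmetric forms on the standard planar carpet. They left the case $d\geq3$ open. Our main theorem answers this question and covers all stationary media.

\begin{theorem}\label{thm1}
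Let $K$ be a GSC and $a$ a stationary medium. There is a random variable $c$, bounded above and below by positive constants depending only on $K$ and $\kappa$, such that the following hold.

(a). Let $x\in K_\infty$. The law of $(k^{-n}X^\omega_{k^{nd_W}t})_{t\geq0}$ started at $x$ converges to the law of $(X_{c(\omega)t})_{t\geq0}$ started at $x$. The convergence is in $\mathbb P$-probability, for the Prokhorov metric on measures on $C([0,\infty),\R^d)$.

(b). For every $o$, $\rho^nR_{n,o}\to R_K/c$ in $\mathbb P$-probability. In particular, $R_{n,o}/R_{n,o'}\to1$.

(c). If $k^l\Z^d$ acts ergodically for every $l\geq0$, then $c$ is deterministic. If $a$ has a finite range of dependence, then $c$ is deterministic and (a), (b) hold almost surely.
\end{theorem}

The scalar nature of the limit comes from the following ergodic theorem. The forms $q$ in it are not assumed to be local, Markovian or positive, or to have any invariance.

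\begin{theorem}\label{thm2}
There are functions $h_j\in\mcF$, harmonic in $K\setminus\partial\square$, with $\sum_j\mcE(h_j)=1$, such that for every $f\in\mcF$,
\[\lim_{n\to\infty}\sup_q\Big|\rho^{-n}\sum_{w\in W_n}q(f\circ\Psi_w)-\Big(\sum_jq(h_j)\Big)\mcE(f)\Big|=0,\]
where $q$ ranges over all quadratic forms on $\mcF$ with $|q|\leq\mcE$.
\end{theorem}

A conservative Dirichlet form on $L^2(K,\mu)$ that satisfies \eqref{eqhk} with some walk dimension has domain $\mcF$ and is comparable to $\mcE$. This follows from the Besov description of such forms in \cite{GHL1}; see also \cite[Lemma 10.1]{CQ}.

\begin{corollary}\label{coro3}
Let $\mcE'$ be such a form. Suppose that for each $n$ there is a quadratic form $q_n\geq0$ on $\mcF\cap C(K)$ with $\mcE'(f)=\sum_{w\in W_n}q_n(f\circ\Psi_w)$. Then $\mcE'$ is a constant multiple of $\mcE$. In particular, on a GSC, a standard self-similar Dirichlet form in the sense of \cite{CQ} with a sub-Gaussian heat kernel estimate is unique up to a constant.
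\end{corollary}

The corollary is false for the full cube and for the Vicsek set \cite{Me}, so the proof has to use both the holes and the borders. It has three steps.

In the first step (Section \ref{sec3}), the boundary Harnack principle provides homogeneous harmonic functions $g_1,\dots,g_d$ at a vertex surrounded by $2^d$ cells. They replace the coordinate functions. We show that one of them can be recovered from any non-constant harmonic function by reflecting and zooming in.

In the second step (Sections \ref{sec4}--\ref{sec6}), we consider operators on $1$-forms that act in the same way on all cells of a given size, up to a phase. These replace constant matrices. Such an operator sends $\dd g_o$ to the gradient of a harmonic function, which a Liouville theorem identifies. A hole then forces the operator to be a scalar. This gives Theorem \ref{thm2} and a random version of it.

In the last step (Sections \ref{sec7}--\ref{sec8}), we run a subadditive argument in the spirit of Dal Maso--Modica \cite{DM}, with the functions $h_j$ in place of affine boundary data.

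Several ingredients have precedents. The transfer operator of Section \ref{sec4} is an infinite dimensional version of the one behind Kusuoka's measure \cite{Kus,JOP}. The relation between such operators and commutants is familiar for Cuntz algebras \cite{BJKW}. Blow-ups of harmonic functions on carpets were used by Hino \cite{H}. The use of a broken row of cells in Proposition \ref{prop54} is related to Kajino's proof that $d_W>2$ \cite{Ka}.

We obtain no rate of convergence, and we do not prove almost sure convergence for general stationary media. We use reflections between adjacent cells, so carpets with cells off the grid, as in \cite{CQ}, are not covered.\vspace{0.2cm}

We write $F_{o,s}=\{x\in\square:x_o=s\}$, $M=K\cap F_{1,0}$ and $K^\circ=K\setminus\partial\square$. The sets $\Psi_wK$, $w\in W_n$, are the \emph{$n$-cells}, and $e_1,\dots,e_d$ is the standard basis. The reflections $x_o\mapsto-x_o$ and $x_o\mapsto1-x_o$ are denoted by $r_o$ and $\gamma_o$. To \emph{unfold} a function on a cell is to extend it to other cells by reflections in the grid hyperplanes. We put $\mathbf e(t)=\exp(2\pi\sqrt{-1}\,t)$ and $\mathbb T^d=\R^d/\Z^d$. Constants $C$ may change from line to line.

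\section{Cells and harmonic functions}\label{sec2}
This section collects the geometric facts and the known estimates that we need.

Non-diagonality passes to $V_n:=\{z_w:w\in W_n\}$. Indeed $V_n=kV_{n-1}+W_1$, and by symmetry the intersection of $V_n$ with a small box is isomorphic to the product of such intersections for $V_{n-1}$ and $W_1$. In particular, the $n$-cells containing a given point are connected through common faces.

\head{Full vertices} A point $x\in k^{-n}\Z^d$ is a \emph{full vertex} if all $2^d$ cubes of level $n$ at $x$ carry cells. The point $p=(k^{-1},\dots,k^{-d})$ is a full vertex, because every digit of each level-$d$ cube at $p$ lies on an edge of $\{0,\dots,k-1\}^d$. For the same reason, all $2^{d-1}$ cubes of level $d-1$ in $\square$ at $p'=(0,k^{-1},\dots,k^{1-d})$ carry cells. The points $\Psi_w(p')$, with $\Psi_wK$ meeting $M$, are dense in $M$.

\begin{lemma}\label{lemma21}
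$K\setminus M$ is a uniform domain in $K$: any $x,y\in K\setminus M$ are joined in $K$ by a curve of diameter at most $C|x-y|$ whose points $z$ satisfy $Cz_1\geq|z-x|\wedge|z-y|$.
\end{lemma}
\begin{proof}
Cells are path connected and contain the edges of their cubes. Call a cell \emph{low} if it meets $M$. Let $T$ be the union of the $1$-cells that are not low and of the edges of the upper faces $\Psi_iF_{1,1}$ of the low ones. The pieces coming from adjacent cubes intersect. So $T$ is a path connected subset of $\{x_1\geq1/k\}$, and it contains $e_1$ and all $\Psi_i(e_1)$.

Fix an address $w_1w_2\cdots$ of $x$, write $\Psi^{j}=\Psi_{w_1\cdots w_j}$, and let $n$ be the last level at which $\Psi^nK$ is low. Then $x\in\Psi^nT$, and $\Psi^jT$ contains $\Psi^{j+1}(e_1)$ and $\Psi^j(e_1)$. Hence, for $m\leq n$, we can join $x$ to $\Psi^m(e_1)$ inside $\Psi^mK$ by a curve on which $Cz_1\geq|z-x|$. The same holds for $y$.

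Let $m\geq0$ be maximal with $|x-y|<k^{-m}$, or $m=0$ if there is no such integer. The $m$-cells of $x$ and $y$ share a vertex $v$ with $v_1\geq k^{-m}$. If the cell of $x$ is not low, join $x$ to $v$ inside it. Otherwise use the curve above, followed by edges of the upper face. Do the same for $y$.
\end{proof}

\head{Energy measures} Let $\Gamma(f,g)$ be the energy measure, with total mass $\mcE(f,g)$. We use the Leibniz and chain rules \cite{FOT}, and the standard fact that $\Gamma(f)$ does not charge level sets of $f$. In particular, it has no atoms. Under \eqref{eqhk}, energy measures do not charge the boundary of a uniform domain \cite[Theorem 2.9]{M1}; for carpets see also \cite{H}. With Lemma \ref{lemma21} and \eqref{eqss}, this gives
\begin{equation}\label{eq21}
\Gamma(f)(K\cap\partial\square)=0,\qquad\Gamma(f,g)(\Psi_wK)=\rho^{-|w|}\mcE(f\circ\Psi_w,g\circ\Psi_w).
\end{equation}

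\head{Harmonic functions} A function $h$, locally in $\mcF$, is \emph{harmonic} in a relatively open set $O\subset K$ if $\mcE(h,\varphi)=0$ for all $\varphi\in\mcF\cap C_c(O)$. The following are standard consequences of \eqref{eqhk}; see \cite{BB2,BBK,GHL2}. Here $A\geq2$ is a constant.

(\textbf{E1}). The Poincar\'e inequality $\int_{B(x,r)}|f-f_{B(x,r)}|^2d\mu\leq Cr^{d_W}\Gamma(f)(B(x,Ar))$ holds. There are cut-off functions for $B(x,r)\subset B(x,2r)$ with energy at most $Cr^{d_H-d_W}$.

(\textbf{E2}). The elliptic Harnack inequality holds, and harmonic functions are locally H\"older continuous. If $h$ is harmonic in $B(x,r)$, then
\[\big(\osc_{B(x,r/A)}h\big)^2\leq Cr^{d_W-d_H}\Gamma(h)(B(x,r)),\qquad\Gamma(h)(B(x,r/A))\leq Cr^{d_H-d_W}\big(\osc_{B(x,r)}h\big)^2.\]
Thus, for harmonic functions modulo constants on a connected open set, local uniform convergence and local convergence in energy are equivalent, and families with locally bounded energy are relatively compact.\vspace{0.2cm}

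For an open set $O\subset K$, let $\Har_M(O)$ be the space of continuous functions on $O$, locally in $\mcF$, that vanish on $M$ and are harmonic in $O\setminus M$. The elliptic Harnack inequality implies the scale invariant boundary Harnack principle on uniform domains \cite[Theorem 1.1]{Ch}. Here it says that there are $A_0,C$ such that, for $x\in M$, small $r$, and non-negative $u,v\in\Har_M(B(x,A_0r))$, we have $\sup u/v\leq C\inf u/v$ on $B(x,r)\setminus M$. We use it in the following form.

(\textbf{E3}). Let $v\in\Har_M(O)$ be positive off $M$, and let $u\in\Har_M(O)$. Then $u/v$ extends continuously to $O$, and the extension is positive if $u>0$ off $M$. For $x\in M\cap O$ and small $r$,
\[\osc_{B(x,r)}(u/v)\leq Cr^\eta\sup_O|u|,\]
where $C$, $\eta>0$ and the range of $r$ do not depend on $u$.

To deduce this, let $u^*$ solve the Dirichlet problem in $B\setminus M$, for a small ball $B$ about $x$, with data that vanish near $x$, equal $1$ near $\partial B$, and are non-negative. Then $|u|\leq u^*\sup|u|\leq Cv\sup|u|$ near $x$. Applying the principle to $(\sup u/v)v-u$ and $u-(\inf u/v)v$ on shrinking balls gives the decay of the oscillation.

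\head{The symmetric blow-up} Let $\hat K=K+\{-1,0\}^d$ and $\bX=\bigcup_nk^n\hat K$. So $\bX$ is the union of the $2^d$ mirror images of $K_\infty$. We write $\bX=K+Z$, where $Z\subset\Z^d$ indexes the unit cells and satisfies $Z=kZ+W_1$. The energy of a continuous function on $\bX$ is the sum of its energies on the unit cells.

Each $k^n\hat K$ is similar to a neighborhood of $p$ in $K$, and its half $\{x_1\geq0\}$ is similar to a neighborhood of $p'$. Hence (\textbf{E1}) and (\textbf{E2}) hold on $\bX$, and (\textbf{E3}) holds on each coordinate half space of $\bX$. Note that the points $e_o$ are full vertices of $\bX$.

\section{Harmonic functions near a vertex}\label{sec3}
In this section, we construct the substitutes for the coordinate functions.

Let $u_0$ minimize $\mcE$ in the closure of $\{f\in\mcF\cap C(K):f|_{F_{1,0}}=0,f|_{F_{1,1}}=1\}$, so that $\mcE(u_0)=R_K^{-1}$. By uniqueness, $0\leq u_0\leq1$, $u_0\circ\gamma_1=1-u_0$, and $u_0\circ\gamma_o=u_0$ for $o\neq1$. Extend $u_0$ to $\hat K$ so that it is odd in $x_1$ and even in the other variables. Symmetrizing test functions shows that the extension is harmonic in $\hat K\cap(-1,1)^d$. By (\textbf{E2}) and symmetry, $u_0\in C(K)$. By the Harnack inequality and Lemma \ref{lemma21}, $u_0>0$ on $K\setminus M$.

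\begin{lemma}\label{lemma31}
There are $\lambda>0$ and harmonic functions $g_1,\dots,g_d$ on $\bX$, permuted by the coordinate permutations, with the following properties.

(a). $g_o$ is odd in $x_o$, even in the other variables, and positive on $\{x_o>0\}$. Moreover $g_o(x/k)=\lambda g_o(x)$.

(b). If $v$ is harmonic near $0$, then $\partial_ov:=\lim_{x\to0}(v-v\circ r_o)/g_o$ exists, and
\[\lambda^{-n}(v-v\circ r_o)(k^{-n}\cdot)\to(\partial_ov)g_o\quad\text{locally in energy on }\bX.\]

(c). Let $v$ be harmonic on $\bX$ and odd in $x_o$, with $\Gamma(v)\leq C\Gamma(g_{o'})$ for some $o'$. Then $v$ is a multiple of $g_o$. In particular, $v=0$ if it is odd in two variables.
\end{lemma}
\begin{proof}
(a). By (\textbf{E3}), $u_0(x/k)=\lambda u_0(x)(1+O(|x|^\eta))$ near $0$, for some $\lambda>0$. So $\lambda^{-n}u_0(k^{-n}x)$ converges locally uniformly on $\bX$, and the limit $g_1$ is positive on $\{x_1>0\}$. It is harmonic by (\textbf{E2}). Permuting the coordinates gives the other $g_o$.

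(b). This follows from (\textbf{E3}), the homogeneity of $g_o$, and (\textbf{E2}).

(c). The functions $v_n=\lambda^nv(k^n\cdot)$ satisfy $\Gamma(v_n)\leq C\Gamma(g_{o'})$ and $v_n(0)=0$. So they are locally bounded, uniformly in $n$. By (\textbf{E3}), $\osc_{B(0,k^nr)}(v/g_o)=\osc_{B(0,r)}(v_n/g_o)\leq Cr^\eta$. Let $n\to\infty$ and then $r\to0$.
\end{proof}

If $h$ is harmonic near a full vertex $x$, we write $\partial_oh(x)=\partial_o\big(h(x+\cdot)\big)$.

\begin{proposition}\label{prop32}
If $h\in\mcF$ is non-constant and harmonic in $K^\circ$, then $\partial_oh(x)\neq0$ for some full vertex $x$ and some $o$.
\end{proposition}
\begin{proof}
We may take $h$ real. Suppose that all $\partial_oh(x)$ vanish. The idea is that no current crosses any face, of any dimension, of any cell.\vspace{0.2cm}

\noindent\textit{Claim 1. Let $O$ be disjoint from $F_{1,1}$. If $u\in\Har_M(O)$ and $u/u_0=0$ on $M\cap O$, then $u$ is harmonic in $O$.}

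First, let $v\in\Har_M(O)$ and $0\leq\varphi\in\mcF\cap C_c(O)$, with $v\geq0$ near $M\cap\operatorname{supp}\varphi$. We check that $\mcE(v,\varphi)\leq0$. Removing a part of $\varphi$ supported off $M$, we may assume $v\geq0$ on $\operatorname{supp}\varphi$. Let $T_\delta(t)=((t-\delta)^+/\delta)\wedge1$. Then $\varphi T_\delta(v)$ is supported off $M$, so
\[0=\mcE\big(v,\varphi T_\delta(v)\big)\geq\int T_\delta(v)\,d\Gamma(v,\varphi)\longrightarrow\mcE(v,\varphi)\quad\text{as }\delta\to0.\]
Apply this to $v=\varepsilon u_0\pm u$. We get $|\mcE(u,\varphi)|\leq\varepsilon|\mcE(u_0,\varphi)|$ for every $\varepsilon>0$, which proves the claim.\vspace{0.2cm}

\noindent\textit{Claim 2. If $w\in W_n$, $y\in K$ and $x=\Psi_w(y)\in K^\circ$, then $h\circ\Psi_w$ is harmonic in a neighborhood of $y$ in $K$.}

We use induction on the number $j$ of faces of $\square$ containing $y$. The case $j=0$ is clear. Let $j\geq1$, and let $L$ be the intersection of these faces. Composing $\Psi_w$ with reflections in the grid hyperplanes through $x$, we obtain similarities $\phi_1=\Psi_w,\phi_2,\dots,\phi_m$ from $K$ onto the $n$-cells containing $x$, with $\phi_s(y)=x$. Let $O$ be a small ball about $y$. By induction, each $f_s=h\circ\phi_s$ is harmonic in $O\setminus L$.

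Suppose that the cells $\phi_sK$ and $\phi_tK$ share a face. Then $\phi_s=\phi_t$ on a face of $\square$ containing $L$, which by symmetry we take to be $F_{1,0}$. So $u=f_s-f_t\in\Har_M(O)$. If $y'\in M\cap O$ has the form $\Psi_v(p')$, then $\phi_s(y')$ is a full vertex, and near $y'$ the function $u$ is the difference of $h$ and its mirror image there. By our assumption and (\textbf{E3}), $(u/u_0)(y')=0$. Such points are dense in $M\cap O$, so $u$ is harmonic in $O$ by Claim 1.

By non-diagonality, $\mcE(f_s,\varphi)$ is therefore independent of $s$, for each $\varphi\in\mcF\cap C_c(O)$. Testing the harmonicity of $h$ against the unfolding of $\varphi$ gives $\sum_s\mcE(f_s,\varphi)=0$. So each term vanishes, and the claim follows.\vspace{0.2cm}

If $\Psi_wK\subset K^\circ$, Claim 2 says that $h\circ\Psi_w$ is harmonic on all of $K$, hence constant. By \eqref{eq21}, $\mcE(h)=0$, a contradiction.
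\end{proof}

In the plane we need one more fact.

\begin{lemma}\label{lemma33}
If $d=2$, there is no constant $C$ with $\Gamma(g_2)\leq C\Gamma(g_1)$.
\end{lemma}
\begin{proof}
Suppose $f\in\mcF\cap C(K)$ vanishes on $F_{1,0}$ and $f\geq m$ on $F_{1,1}$. Then $\mcE(u_0,f)\geq m\mcE(u_0)$. Indeed, truncation at $1$ shows that $\mcE(u_0+t(f-mu_0))\geq\mcE(u_0)$ for $t>0$.

Let $w$ range over the $n$-cells meeting $M$, and let $m_w$ be the minimum of $u_0$ on the segment $\Psi_wF_{1,1}$. Let $v=u_0\circ\Psi_w^{-1}$ on these cells and $v=1$ elsewhere. Then $v$ has the boundary values of $u_0$, so
\[\mcE(u_0)=\mcE(u_0,v)=\rho^{-n}\sum_w\mcE(u_0\circ\Psi_w,u_0)\geq\rho^{-n}\mcE(u_0)\sum_wm_w.\]
Thus $\sum_wm_w\leq\rho^n$. Here $\rho<1$, since $d_H<2\leq d_W$.

Fix $\delta=k^{-n_0}$ such that $g_1\leq Cu_0$ on $K\cap[0,\delta]^2$. If $\Gamma(g_2)\leq C\Gamma(g_1)$, then (\textbf{E2}) gives $\osc_{B(x,\varepsilon k^{-n})}g_2\leq Cg_1(x)$ whenever $x_1=k^{-n}$, for a fixed small $\varepsilon$. Cover each segment $\Psi_wF_{1,1}\subset[0,\delta]^2$ by boundedly many such balls and use the Harnack inequality along it. We obtain
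\[g_2(k^{-n},\delta)=g_2(k^{-n},\delta)-g_2(k^{-n},0)\leq C\sum_wm_w\to0.\]
This contradicts $g_2(0,\delta)>0$.
\end{proof}

\section{A transfer operator}\label{sec4}
In this section, we describe zooming in by an operator on a Hilbert space and prove its compactness properties. In Sections \ref{sec4}--\ref{sec7}, we allow complex valued functions and extend quadratic forms to Hermitian ones.

\head{The space of $1$-forms} Let $\mcH_0$ be the Hilbert space of $\mcF$ modulo constants, with inner product $\mcE$. Let $\mcH_n=\bigoplus_{w\in W_n}\mcH_0$. By \eqref{eqss}, the map $(f_w)_w\mapsto(\rho^{-1/2}f_w\circ\Psi_i)_{wi}$ embeds $\mcH_n$ isometrically in $\mcH_{n+1}$. Let $\mcH$ be the completion of $\bigcup_n\mcH_n$.

Prefixing the letter $i$ defines an isometry $S_i$ of $\mcH$. We have
\[S_i^*S_j=\delta_{ij}I,\qquad\sum_iS_iS_i^*=I,\qquad S_w^*f=\rho^{-|w|/2}f\circ\Psi_w\quad(f\in\mcH_0),\]
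where $S_w=S_{w_1}\cdots S_{w_n}$. By \eqref{eq21}, $\langle S_w^*f,S_w^*g\rangle=\Gamma(f,g)(\Psi_wK)$. The isometries of $\square$ act unitarily on $\mcH$ and permute the $S_i$. Let $\Har\subset\mcH_0$ be the closed subspace of functions harmonic in $K^\circ$, and let $\Pi$ be the orthogonal projection of $\mcH$ onto $\Har$.

\head{States} A \emph{state} is a positive operator on $\mcH$ of trace $1$. We write $\xi\otimes\xi$ for $\langle\cdot,\xi\rangle\xi$, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. For $\theta\in\mathbb T^d$, put
\[\Phi_\theta(B)=\sum_{i\in W_1}\mathbf e(\theta\cdot i)S_iBS_i^*,\qquad\Phi=\Phi_0,\qquad\Phi_*(T)=\sum_{i\in W_1}S_i^*TS_i.\]
Then $\Phi$ is a unital $*$-homomorphism, $\tr(T\Phi(B))=\tr(\Phi_*(T)B)$, and $\Phi_*$ is a contraction for $\|\cdot\|_1$. A state $D$ is \emph{invariant} if $\Phi_*(D)=D$.

For $|w|\geq1$, let $O_w$ be the set of points of $K$ at $l^\infty$-distance less than $k^{-|w|}/2$ from $\Psi_w\square$.

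\begin{lemma}\label{lemma41}
For each $\varepsilon>0$ there are a finite rank projection $P$ and an integer $L$ such that, for every $w$ and every $h\in\mcF$ harmonic in $O_w$,
\[\|(I-P)S_w^*h\|^2+\max_{v\in W_L}\|S_{wv}^*h\|^2\leq\varepsilon\,\Gamma(h)(O_w).\]
\end{lemma}
\begin{proof}
Up to similarity there are finitely many pairs $(O_w,\Psi_wK)$. By (\textbf{E2}), the vectors $S_w^*h$ with $\Gamma(h)(O_w)\leq1$ therefore lie in a fixed compact subset of $\mcH_0$. This gives $P$. Since energy measures have no atoms, $\max_{v\in W_L}\|S_v^*f\|\to0$ for each $f\in\mcH_0$, and the convergence is uniform on compact sets.
\end{proof}

\begin{lemma}\label{lemma42}
Let $T\geq0$ be of trace class. Then $\tr\big((I-\Pi)\Phi_*^n(T)\big)\to0$. Moreover, for each $\varepsilon>0$ there is a finite rank projection $P$ with $\sup_n\tr\big((I-P)\Phi_*^n(T)\big)\leq\varepsilon$.
\end{lemma}
\begin{proof}
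For $\xi\in\mcH_m$, $\Phi_*^m(\xi\otimes\xi)$ is a finite sum of operators $f\otimes f$ with $f\in\mcH_0$. So by approximation it suffices to treat $T=f\otimes f$ with $f\in\mcF\cap C(K)$ real. Then $\tr(B\Phi_*^n(T))=\sum_{w\in W_n}\langle BS_w^*f,S_w^*f\rangle$.

Write $f=f_w+h_w$, where $f_w$ is the $\mcE$-orthogonal projection of $f$ onto the closure of $\mcF\cap C_c(O_w)$, so that $h_w$ is harmonic in $O_w$. Split $W_n$ according to $z_w$ modulo $3$. Within one class the sets $O_w$ are disjoint, so the sum $f^{(n)}$ of the corresponding $f_w$ satisfies
\[\mcE(f^{(n)})=\sum\mcE(f_w)=\mcE(f,f^{(n)}).\]
In particular $\mcE(f^{(n)})\leq\mcE(f)$. By the maximum principle $f^{(n)}\to0$ uniformly, hence weakly in $\mcF$. The identity above then shows that $\sum_{w\in W_n}\mcE(f_w)\to0$.

So we may replace $S_w^*f$ by $S_w^*h_w\in\Har$, with a total error tending to $0$. This proves the first assertion. The second follows from Lemma \ref{lemma41} and $\sum_w\Gamma(h_w)(O_w)\leq C\mcE(f)$, after enlarging $P$ to take care of finitely many $n$.
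\end{proof}

By Lemma \ref{lemma42}, for any state $T$ the averages $\frac1n\sum_{m<n}\Phi_*^m(T)$ are relatively compact in trace norm. Their limit points are invariant states, and every invariant state has its range in $\Har$. Let $\mcR$ be the closed span of the ranges of all invariant states. Then $\{0\}\neq\mcR\subset\Har$, and $\mcR$ is preserved by the isometries of $\square$.

\section{Bloch operators}\label{sec5}
In this section, we prove that an operator which acts identically on all cells of each level is a scalar.

A \emph{form on $\bX$} is a family $\xi=(\xi_{j,z})_{j\in\Z,z\in Z}$ in $\mcH$ with $\xi_{j+1,kz+i}=S_i^*\xi_{j,z}$. It is determined by its components at any one level $j$. The \emph{gradient} of a function $v$ is
\[(\dd v)_{j,z}=\rho^{-j/2}v\big(k^{-j}(\cdot+z)\big).\]
Coordinate permutations and the reflections $r_o$ act on forms, compatibly with $\dd$. For example, $(r_o\xi)_{j,z}=\gamma_o\xi_{j,z'}$, where $z'$ is $z$ with $z_o$ replaced by $-1-z_o$.

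\begin{definition}\label{def51}
A \emph{Bloch operator} is a sequence $B=(B_j)_{j\in\Z}$ of bounded operators on $\mcH$, together with a \emph{frequency} $\theta=(\theta_j)_{j\in\Z}$ in $\mathbb T^d$, such that
\[\theta_j=k\theta_{j+1},\qquad B_j=\Phi_{\theta_{j+1}}(B_{j+1}).\]
It acts on forms by $(B\xi)_{j,z}=\mathbf e(\theta_j\cdot z)B_j\xi_{j,z}$. It is \emph{admissible} if $B_j\mcR\subset\Har$ for all $j$. We denote by $\msA$ the $*$-algebra of Bloch operators of frequency $0$.
\end{definition}

The norm $\|B_j\|$ does not depend on $j$. Products and adjoints of Bloch operators are Bloch operators, with frequencies added and negated respectively. Conjugation by a permutation or by $r_o$ transforms the frequency by the same map, and preserves admissibility.

\begin{lemma}\label{lemma52}
Every $A\in\msA$ is admissible.
\end{lemma}
\begin{proof}
Fix $j$ and an invariant state $D$, and put $T_n=A_{j+n}D^{1/2}$. Then $T_nT_n^*=\Phi_*^n(A_jDA_j^*)$ and $T_n^*T_n\leq\|A_0\|^2D$. By Lemma \ref{lemma42}, $\{T_n\}$ is relatively compact for $\|\cdot\|_2$, and $\|(I-\Pi)T_n\|_2\to0$. The invariance of $D$ gives
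\[\|T_n-T_m\|_2^2=\tr\big(D\,\Phi(|A_{j+n+1}-A_{j+m+1}|^2)\big)=\|T_{n+1}-T_{m+1}\|_2^2.\]
With compactness, this shows that $T_{n_l}\to T_0$ for some $n_l\to\infty$. Hence $(I-\Pi)T_0=0$.
\end{proof}

\begin{lemma}\label{lemma53}
Let $B$ be admissible. For each $o$, $B\dd g_o$ is the gradient of a harmonic function on $\bX$. If $B$ commutes with $r_o$, then $B\dd g_o$ is a multiple of $\dd g_o$.
\end{lemma}
\begin{proof}
Take $0\neq h\in\mcR$, and choose $x$ and $o$ as in Proposition \ref{prop32}. For a function $f$ on $K$, write $f^{[n]}=f(x+k^{-n}\cdot)$. This is defined on any given bounded part of $\bX$ once $n$ is large. There, by Definition \ref{def51},
\[B\dd h^{[n]}=\mathbf e(-\theta_0\cdot k^nx)\,\dd(B_{-n}h)^{[n]},\]
which is the gradient of a harmonic function. The same holds for $r_oBr_o$ in place of $B$. So $\lambda^{-n}B\dd(h^{[n]}-h^{[n]}\circ r_o)$ is also the gradient of a harmonic function there. By Lemma \ref{lemma31} (b), it converges on each cell to $\partial_oh(x)B\dd g_o$. By (\textbf{E2}), the first assertion holds for this $o$ and all admissible $B$. Conjugating by permutations gives it for every $o$.

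Write $B\dd g_o=\dd v$ with $v(0)=0$. Then $\Gamma(v)\leq\|B_0\|^2\Gamma(g_o)$. If $B$ commutes with $r_o$, then $v$ is odd in $x_o$, and Lemma \ref{lemma31} (c) applies.
\end{proof}

The next proposition is where the holes enter.

\begin{proposition}\label{prop54}
If $A\in\msA$ commutes with $r_1,\dots,r_d$, then $A$ is a scalar.
\end{proposition}
\begin{proof}
Let $\msA_r$ be the $*$-algebra of such $A$. For $A\in\msA_r$, all $A_j$ commute with the group $G$ generated by $\gamma_1,\dots,\gamma_d$. By Lemma \ref{lemma53}, $A\dd g_o=\alpha_o(A)\dd g_o$, where $\alpha_o$ is linear and $\alpha_o(A^*)=\overline{\alpha_o(A)}$.\vspace{0.2cm}

\noindent\textit{Step 1. $\alpha_1=\cdots=\alpha_d$.}

Otherwise, by permutation symmetry, $\alpha_1\neq\alpha_o$ for every $o\neq1$. Fix $o\neq1$ and a self-adjoint $A$ with $\alpha_1(A)\neq\alpha_o(A)$. Let $z\in Z$, $\gamma\in G$ and $v\in W_n$. The vectors $S_v^*\big(g_1(\cdot+z)\big)$ and $S_v^*(g_o\circ\gamma)$ lie in different eigenspaces of $A_n$, so they are orthogonal. Hence $\Gamma\big(g_1(\cdot+z),g_o\circ\gamma\big)=0$ on $K$. Put
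\[\psi=\prod_{o\neq1}\prod_{\gamma\in G}g_o\circ\gamma\in\mcF\cap C(K).\]
This function is $G$-invariant, vanishes on the faces $F_{o,s}$ with $o\neq1$, and is positive elsewhere. By the Leibniz rule, $\Gamma(g_1(\cdot+z),\psi)=0$ for all $z\in Z$.

There is a broken row: for some $z'$ and some $0<m<k$, the digits $z^{(t)}=(t,z')$ belong to $W_1$ for $0\leq t<m$ but not for $t=m$. If there were none, then by symmetry every row in any direction $e_o$ that starts at a digit with $i_o=0$ would be complete. Starting from $0$, we would get $W_1=\{0,\dots,k-1\}^d$.

Define $\varphi=g_1\cdot\psi(\cdot-z^{(t)})$ on $K+z^{(t)}$ for $0\leq t<m$, and $\varphi=0$ on the rest of $\bX$. It vanishes on the sides of the row and on $\{x_1=0\}$, and the far end of the row faces a hole. So $\varphi$ is continuous and is a legitimate test function. Therefore
\[0=\mcE(g_1,\varphi)=\sum_{t<m}\int_K\psi\,d\Gamma\big(g_1(\cdot+z^{(t)})\big).\]
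Since $\psi(p')>0$, $g_1$ is constant on a small cell at $p'+z^{(0)}$. This is impossible, because $g_1$ vanishes at that point and is positive on $\{x_1>0\}$.\vspace{0.2cm}

\noindent\textit{Step 2. The kernel $\mathscr J$ of $\alpha_1$ is zero.}

By Step 1 and the homogeneity of $g_o$, we have $A_j(g_o|_K)=\alpha_1(A)g_o|_K$ for all $j$ and $o$. So $\mathscr J$ is preserved by shifts of the index $j$, and the closed subspace
\[\mathcal N=\{\xi\in\mcH:A_0\xi=0\text{ for all }A\in\mathscr J\}\]
contains every $g_o|_K$. Since $A_0S_i=S_iA_1$ and $A_0S_i^*=S_i^*A_{-1}$, both $\mathcal N$ and $\mathcal N^\perp$ are preserved by $S_i$, $S_i^*$ and $G$.

Suppose $\mathcal N^\perp\neq\{0\}$. Averaging as in Section \ref{sec4} gives an invariant state with range in $\mathcal N^\perp$, hence a non-zero $h\in\Har\cap\mathcal N^\perp$. Choose $x$ and $o$ by Proposition \ref{prop32}. The restriction of $h^{[n]}-h^{[n]}\circ r_o$ to $K$ is a multiple of $S_w^*h-\gamma_oS_{w'}^*h$ for two adjacent $n$-cells $w,w'$, so it lies in $\mathcal N^\perp$. By Lemma \ref{lemma31} (b), $g_o|_K\in\mathcal N^\perp$, a contradiction. So $\mathcal N=\mcH$ and $\mathscr J=\{0\}$.
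\end{proof}

\begin{lemma}\label{lemma55}
Let $U$ be an admissible unitary Bloch operator with $r_oUr_o=\pm U$ for each $o$. Then $U$ commutes with every $r_o$.
\end{lemma}
\begin{proof}
Let $J=\{o:r_oUr_o=-U\}$, and suppose $J\neq\emptyset$. By Lemma \ref{lemma53}, $U\dd g_o=\dd v_o$ with $v_o$ harmonic, $v_o(0)=0$ and $\Gamma(v_o)=\Gamma(g_o)$. The function $v_o$ is odd in the variables of the symmetric difference $J\triangle\{o\}$. By Lemma \ref{lemma31} (c), $\#(J\triangle\{o\})\leq1$ for every $o$. This forces $d=2$ and $J=\{1,2\}$. But then $v_2$ is a multiple of $g_1$, contrary to Lemma \ref{lemma33}.
\end{proof}

\begin{theorem}\label{thm56}
$\msA=\mathbb CI$.
\end{theorem}
\begin{proof}
Every element of $\msA$ is a sum of elements $A$ with $r_oAr_o=\pm A$ for each $o$. For such an $A$, both $A^*A$ and $AA^*$ are scalars by Proposition \ref{prop54}, so $A$ is a multiple of a unitary. By Lemmas \ref{lemma52} and \ref{lemma55}, $A$ commutes with every $r_o$. Apply Proposition \ref{prop54} again.
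\end{proof}

\section{Ergodic theorems}\label{sec6}
In this section, we prove Theorem \ref{thm2} and extend it to stationary families of forms.

\begin{proposition}\label{prop61}
There is a unique invariant state $D$, and $\|\Phi_*^n(T)-D\|_1\to0$ for every state $T$.
\end{proposition}
\begin{proof}
Let $D$ be invariant, and let $B^{(n)}$ be any operators of norm at most $1$. Every subsequence has a further subsequence along which $\Phi^{n-j}(B^{(n)})$ converges weakly, for each $j\in\Z$, to some $A_j$. Then $(A_j)\in\msA$, so $A_0$ is a scalar. Along this subsequence,
\[\tr\big((\Phi_*^n(T)-D)B^{(n)}\big)=\tr\big((T-D)\Phi^n(B^{(n)})\big)\to\tr\big((T-D)A_0\big)=0.\]
Since the $B^{(n)}$ are arbitrary, the proposition follows.
\end{proof}

By uniqueness, $D$ commutes with complex conjugation and with the isometries of $\square$. The space $\mcR$ is the closure of its range.

\begin{proof}[Proof of Theorem \ref{thm2}]
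Write $D=\sum_jh_j\otimes h_j$ with $h_j\in\Har$ real. A form $q$ with $|q|\leq\mcE$ is given by an operator $B$ on $\mcH_0$ of norm at most $1$, which we extend by zero. The expression in the theorem equals $\big|\tr\big(B(\Phi_*^n(f\otimes f)-\mcE(f)D)\big)\big|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro3}]
Let $n\geq d$ and $\varphi\in\mcF\cap C(K)$. Let $f$ be the unfolding of $\varphi(k^n\cdot)$ from $k^{-n}K$ to $K$. Then $\mcE(f)=N^n\rho^{-n}\mcE(\varphi)$, and $f\circ\Psi_w=\varphi$ whenever $z_w\in2\Z^d$. There are at least $N^{n-d}$ such words, since the parity can be adjusted by choosing the last $d$ letters in $\{0,e_1,\dots,e_d\}$. As $\mcE'\leq C\mcE$, we get $\rho^nq_n\leq C\mcE$.

Apply Theorem \ref{thm2} to the continuous extensions of $\rho^nq_n$. It gives numbers $t_n$ with $t_n\mcE(f)\to\mcE'(f)$ for all $f\in\mcF\cap C(K)$, and the corollary follows by density.
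\end{proof}

For random media we also have to rule out non-zero frequencies.

\begin{lemma}\label{lemma62}
A unitary Bloch operator $U$ such that all $U_j$ commute with $D$ has frequency $0$.
\end{lemma}
\begin{proof}
These operators are admissible, and they form a group which is stable under conjugation by each $r_o$. Write $\theta^o=(\theta_j\cdot e_o)_{j\in\Z}$. We make two observations.

(i). If $2\theta^o=0$, then $U^*r_oUr_o$ has frequency $0$. By Theorem \ref{thm56} it is a scalar, so $r_oUr_o=\pm U$.

(ii). If $U$ commutes with $r_o$, then $\theta^{o'}=0$ for all $o'\neq o$. Indeed, $U\dd g_o=\alpha\,\dd g_o$ with $|\alpha|=1$, by Lemma \ref{lemma53}. So $(\dd g_o)_{n,0}$ and $(\dd g_o)_{n,k^ne_{o'}}$ are eigenvectors of $U_n$, with eigenvalues $\alpha$ and $\mathbf e(-\theta_0\cdot e_{o'})\alpha$. Now $e_{o'}$ is a full vertex on $\{x_o=0\}$, and $\partial_og_o(e_{o'})>0$ by (\textbf{E3}). By Lemma \ref{lemma31} (b), both vectors, once normalized, converge to the normalization of $g_o|_K$. They are not orthogonal for large $n$, so $\theta_0\cdot e_{o'}=0$. Shifting the index gives the same for every $\theta_j$.

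Now take any $U$ in the group, and $o'\neq o$. The operator $U'=U^*r_{o'}Ur_{o'}$ has frequency $-2\theta^{o'}e_{o'}$. By (i), $(U')^2$ commutes with $r_o$, and by (ii), $4\theta^{o'}=0$. Hence $4\theta=0$. If $\theta\neq0$, then one of $U$, $U^2$ has a frequency of order exactly $2$. By (i) and Lemma \ref{lemma55} it commutes with every $r_o$, so its frequency is $0$ by (ii). This is a contradiction.
\end{proof}

\begin{proposition}\label{prop63}
Let $B$ be a bounded operator on $\mcH$ and $\theta\in\mathbb T^d$. Then
\[B^{(n)}:=\sum_{w\in W_n}\mathbf e(\theta\cdot z_w)S_wBS_w^*\]
converges weakly to a scalar. The scalar is $0$ unless $k^l\theta=0$ for some $l$.
\end{proposition}
\begin{proof}
We have $B^{(n+1)}=\Phi_{k^n\theta}(B^{(n)})$. If $k^l\theta=0$, Proposition \ref{prop61} gives the limit $\tr(DB^{(l)})I$. Assume there is no such $l$. Since multiplication by $k$ is expanding near $0$, $k^n\theta$ does not tend to $0$.

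We first show that $m_n=\|D^{1/2}B^{(n)}D^{1/2}\|_1$ is non-increasing. The row operator $T=(S_i^*D^{1/2})_i:\mcH^N\to\mcH$ satisfies $TT^*=D$, so $T=D^{1/2}V$ for a partial isometry $V$. Hence $\|T^*B^{(n)}T\|_1\leq m_n$. The diagonal blocks of $T^*B^{(n)}T$ are $D^{1/2}S_iB^{(n)}S_i^*D^{1/2}$, so their trace norms add up to at most $m_n$. Thus $m_{n+1}\leq m_n$. Let $m=\lim m_n$.

Given any subsequence, pass to a further one along which $k^{n-j}\theta\to\theta_j$ and $B^{(n-j)}\to B_j$ weakly, for all $j\in\Z$. Then $(B_j)$ is a Bloch operator. As $D^{1/2}$ is Hilbert--Schmidt, $\|D^{1/2}B_jD^{1/2}\|_1=m$ for all $j$. By Theorem \ref{thm56}, $B_j^*B_j=B_jB_j^*=b^2I$ for some $b\geq0$. If $b=0$, then $m=0$.

Suppose $b>0$. Put $U_j=B_j/b$ and $D_j=U_jDU_j^*$. Then $D_{j+1}=\Phi_*(D_j)$, so $D_j\to D$ in trace norm as $j\to+\infty$. The Powers--St\o rmer inequality $\|D_j^{1/2}-D^{1/2}\|_2^2\leq\|D_j-D\|_1$ gives
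\[m/b=\|D^{1/2}D_j^{1/2}\|_1\to1.\]
So $b=m$, and $\|D^{1/2}D_j^{1/2}\|_1=1=\|D^{1/2}\|_2\|D_j^{1/2}\|_2$ for every $j\in\Z$. Equality in the Cauchy--Schwarz inequality gives $D_j=D$. By Lemma \ref{lemma62}, $\theta_0=0$.

We have shown that $b=m$ for every such subsequence, and that $\theta_0=0$ if $m>0$. Some subsequence has $\theta_0\neq0$, so $m=0$. Hence every weak limit point of $B^{(n)}$ is $0$.
\end{proof}

\begin{theorem}\label{thm64}
Let $\tau$ be a measure preserving action of $\Z^d$, and let $B(\omega)$ be a uniformly bounded, weakly measurable family of operators on $\mcH$. There is a random variable $\bar B$ with $\E\bar B=\tr(D\,\E B)$ such that, for every $\xi\in\mcH$,
\[\sum_{w\in W_n}\big\langle B(\tau_{z_w}\omega)S_w^*\xi,S_w^*\xi\big\rangle\to\bar B(\omega)\|\xi\|^2\quad\text{in }L^2(\mathbb P).\]
If every $k^l\Z^d$ acts ergodically, then $\bar B$ is constant.
\end{theorem}
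\begin{proof}
First let $B(\omega)=\varphi(\omega)B$ with $\varphi$ scalar. Let $E(d\theta)$ be the spectral measure of the action on $L^2(\mathbb P)$. The sum equals $\int_{\mathbb T^d}\langle B^{(n)}\xi,\xi\rangle E(d\theta)\varphi$, with $B^{(n)}$ as in Proposition \ref{prop63}. By bounded convergence it tends to $\|\xi\|^2\bar B$. Here $\bar B$ does not depend on $\xi$, and it lies in the closed span of the functions invariant under some $k^l\Z^d$.

By linearity, the same holds for $PB(\omega)P$ whenever $P$ is a finite rank projection. Replacing $B$ by $PBP$ changes the sum by at most
\[2\sup\|B\|\,\|\xi\|\,\tr\big((I-P)\Phi_*^n(\xi\otimes\xi)\big)^{1/2}.\]
By Proposition \ref{prop61}, this tends to $0$ as $P\uparrow I$, uniformly in $n$. The value of $\E\bar B$ also follows from Proposition \ref{prop61}.
\end{proof}

The almost sure statement will use the following decay.

\begin{lemma}\label{lemma65}
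Let $\pi(w)=\tr(S_w^*DS_w)$ and $\pi_n=\max_{w\in W_n}\pi(w)$. Then $\pi_n\leq C\vartheta^n$ for some $\vartheta<1$.
\end{lemma}
\begin{proof}
We have $\pi(w)=\sum_j\Gamma(h_j)(\Psi_wK)$, and by invariance $\pi(w)=\sum_{u\in W_m}\pi(uw)$ for every $m$. Take $L$ from Lemma \ref{lemma41} with $\varepsilon=3^{-d}/2$. Let $w\in W_n$ and $v\in W_L$.

If the cell $uw$ does not meet $\partial\square$, then $O_{uw}\subset K^\circ$. So $\pi(uwv)\leq\varepsilon\sum_t\pi(t)$, where $t\in W_{m+n}$ ranges over the words with $z_t-z_{uw}\in\{-1,0,1\}^d$. Fix this difference and let $u$ vary. The resulting words $t$ are distinct and have the same last $n$ letters, so they contribute at most $\pi_n$. The remaining $u$ contribute $o(1)$ as $m\to\infty$, by \eqref{eq21}. Hence $\pi_{n+L}\leq3^d\varepsilon\pi_n=\pi_n/2$.
\end{proof}

\section{A subadditive quantity}\label{sec7}
In this section, we define the constant $c$. For $u\in H^1(\mcP_n)$, put
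\[\mcD_n^\omega(u)=\rho^{-n}\int_{\mcP_n}\nabla u\cdot a(x,\omega)\nabla u\,dx.\]

\head{Interpolation} Fix a Lipschitz function $\chi:\R^d\to[0,1]$ that equals $1$ on $\square$ and is supported in $(-\frac13,\frac43)^d$. For $f\in L^1(K,\mu)$, let $[f]_w=\int f\circ\Psi_w\,d\mu$, and define on $\mcP_n$
\[I_nf=\sum_{w\in W_n}[f]_w\,\chi(\cdot-z_w)\Big/\sum_{w\in W_n}\chi(\cdot-z_w).\]
For $f\in C(K)$, we write $u_n\rightarrowtail f$ if $\|u_n-I_nf\|_{L^\infty(\mcP_n)}\to0$.

\begin{lemma}\label{lemma71}
(a). For $f\in\mcF$ and a.e. $x\in\mcP_n$, we have $\rho^{-n}|\nabla I_nf(x)|^2\leq C\sum_w\|S_w^*f\|^2$. The sum is over those $w\in W_n$ for which $z_w+\square$ is within $l^\infty$-distance $\frac13$ of $x$.

(b). If $u_n\rightarrowtail f$ along a subsequence and $\mcD_n^\omega(u_n)$ is bounded, then $f\in\mcF$ and $\mcE(f)\leq C\liminf\mcD_n^\omega(u_n)$.
\end{lemma}
\begin{proof}
(a). By density we may take $f$ continuous. If $\varphi\in\mcF\cap C(K)$ vanishes on $M$, then its odd unfolding to $\hat K$ has mean zero on balls about $0$. The Poincar\'e inequalities on such a ball and on $K$ give $|\int\varphi\,d\mu|^2\leq C\mcE(\varphi)$. For $z_w-z_{w'}=e_o$, apply this to $f\circ\Psi_w-f\circ\Psi_{w'}\circ\gamma_o$, which vanishes on $F_{o,0}$. We get
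\[\rho^{-n}\big|[f]_w-[f]_{w'}\big|^2\leq C\big(\|S_w^*f\|^2+\|S_{w'}^*f\|^2\big).\]
The cubes within distance $\frac13$ of $x$ form a small box, so (a) follows from non-diagonality.

(b). By (\textbf{E1}), there is a partition of unity $\{\psi_w\}_{w\in W_n}$ on $K$, with $\psi_w$ supported in $O_w$ and $\mcE(\psi_w)\leq C\rho^{-n}$. Let $f_n=\sum_w\psi_w\int_{z_w+\square}u_n\,dx$. Then $f_n\to f$ uniformly. The Euclidean Poincar\'e inequality on pairs of adjacent cubes and non-diagonality give $\mcE(f_n)\leq C\mcD_n^\omega(u_n)$. Now use the lower semicontinuity of $\mcE$.
\end{proof}

\head{The forms $Q_m$} A unit cube of $\mcP_m$ is a \emph{border cube} if it meets $\partial[0,k^m]^d$. For $f\in\mcH_0$, define
\begin{align*}
b_m(f)&=\sum_{o,s}\ \sum_{w\in W_m:\ \Psi_wK\cap F_{o,s}\neq\emptyset}\|S_w^*f\|^2,\\
Q_m^\omega(f)&=\min\big\{\mcD_m^\omega(u):u=I_mf\text{ on the border cubes}\big\}+C_0b_m(f),
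\end{align*}
where $C_0$ is fixed in the next lemma. By \eqref{eq21}, $b_m(f)\to0$. By Lemma \ref{lemma71} (a), $Q_m^\omega$ is a quadratic form with $0\leq Q_m^\omega\leq C\mcE$. It depends measurably on $\omega$, and only through $a|_{\mcP_m}$. The form $Q_0$ is deterministic.

Extend $Q_m^\omega$ to $\mcH$ by orthogonal projection onto $\mcH_0$. For $m\leq n$ and $\xi\in\mcH$, put
\[Y_{n,m}(\xi)=\sum_{w\in W_{n-m}}Q_m^{\tau_{k^mz_w}\omega}(S_w^*\xi)\leq C\|\xi\|^2.\]
The term $b_m$ is included to make the following inequality exact.

\begin{lemma}\label{lemma72}
Let $C_0=C_0(K,\kappa)$ be large enough. For $f\in\mcF$ and $m\leq n$, there is $J_{n,m}f\in H^1(\mcP_n)$, equal to $I_nf$ on the border cubes, such that
\[Q_n^\omega(f)\leq\mcD_n^\omega(J_{n,m}f)+C_0b_n(f)\leq Y_{n,m}(f).\]
If $f$ is continuous and $m$ is fixed, then $J_{n,m}f\rightarrowtail f$.
\end{lemma}
\begin{proof}
$\mcP_n$ is the union of the blocks $k^mz_w+\mcP_m$, $w\in W_{n-m}$. On each block, let $u_w$ be the minimizer in the definition of $Q_m$ for the data $f\circ\Psi_w$. Let $J_{n,m}f$ equal $I_nf$ on the border cubes of all blocks, and $u_w$ on the other cubes.

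Call $\{x_o=jk^m\}$, $0<j<k^{n-m}$, an \emph{inner hyperplane}, and let $H$ be the set of points of $\mcP_n$ within distance $\frac13$ of one. Off $H$, $I_nf$ agrees with the interpolation $I_m(f\circ\Psi_w)$ of the block. So $J_{n,m}f\in H^1(\mcP_n)$, and it agrees with $u_w$ off $H$.

On $H$ we have $J_{n,m}f=I_nf$. By Lemma \ref{lemma71} (a), its energy there is at most $C_0\sum_v\|S_v^*f\|^2$, where $v\in W_n$ ranges over the cubes with a face on an inner hyperplane. This fixes $C_0$. The last sum is at most $\sum_{w\in W_{n-m}}b_m(S_w^*f)-b_n(f)$, which proves the inequality. The final assertion follows from the maximum principle on each block.
\end{proof}

Applying Lemma \ref{lemma72} on blocks of size $k^{m+1}$, we get
\begin{equation}\label{eq71}
\Delta_{n,m}(\xi):=Y_{n,m}(\xi)-Y_{n,m+1}(\xi)\geq0,\qquad\forall\xi\in\mcH_l,\ m<n-l.
\end{equation}
Theorem \ref{thm64}, for the action $z\mapsto\tau_{k^mz}$, gives random variables $c_m$ such that
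\begin{equation}\label{eq72}
Y_{n,m}(\xi)\to c_m\|\xi\|^2\quad\text{as }n\to\infty,
\end{equation}
in $L^2(\mathbb P)$, for each $m$ and $\xi\in\mcH$. By \eqref{eq71}, $c_m$ is non-increasing. We define
\[c=\lim_{m\to\infty}c_m,\qquad\delta_m=\E c_m-\E c_{m+1}\geq0,\]
and note that $\sum_m\delta_m<\infty$.

We still need to understand blocks of macroscopic size. Let $\mathcal S_l$ be the set of $\xi\in\mcH$ with $\Phi_*^l(\xi\otimes\xi)\leq C_\xi D$ for some constant $C_\xi$. Then $\mathcal S_l\subset\mathcal S_{l+1}$ and $\mathcal S_l\subset\mcH_l$. The union $\bigcup_l\mathcal S_l$ is dense in $\mcH$. Indeed, let $P$ be the spectral projection of $D$ for $[\varepsilon,1]$. Then $\Phi^l(P)\xi\in\mathcal S_l$, and $\|\xi-\Phi^l(P)\xi\|^2\to\|\xi\|^2\tr(D(I-P))$ by Proposition \ref{prop61}. This is small when $\varepsilon$ is small.

\begin{proposition}\label{prop73}
For $\xi\in\mathcal S_l$,
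\begin{equation}\label{eq73}
Y_{n,n-l}(\xi)\to c\|\xi\|^2\quad\text{as }n\to\infty,
\end{equation}
in $L^1(\mathbb P)$. If $a$ has a finite range of dependence, then $c_m$ and $c$ are constants, and \eqref{eq72}, \eqref{eq73} hold almost surely for such $\xi$.
\end{proposition}
\begin{proof}
Let $q_m^\omega=Y_{m+1,m}-Q_{m+1}^\omega$ on $\mcH_0$, regarded as an operator. Then $0\leq q_m^\omega\leq CI$, and $\tr(D\,\E q_m)=\delta_m$ by the invariance of $D$. For $m<n-l$,
\[\Delta_{n,m}(\xi)=\sum_{w\in W_{n-m-1}}t_w,\qquad t_w=q_m^{\tau_{k^{m+1}z_w}\omega}(S_w^*\xi).\]
Hence $\E\Delta_{n,m}(\xi)\leq C_\xi\delta_m$, and
\[\E|Y_{n,m}(\xi)-Y_{n,n-l}(\xi)|\leq C_\xi\sum_{j\geq m}\delta_j.\]
Letting $n\to\infty$ and then $m\to\infty$, we obtain \eqref{eq73} from \eqref{eq72}.

Now assume a finite range of dependence. Each $t_w$ is independent of all but a bounded number of the others. By Lemma \ref{lemma65}, $0\leq t_w\leq C\|S_w^*\xi\|^2\leq C\vartheta^{n-m}$, with constants depending on $\xi$. So
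\[\operatorname{Var}\Delta_{n,m}(\xi)\leq C\sum_w\E t_w^2\leq C\vartheta^{n-m}\delta_m.\]
Since $Y_{n,0}$ is deterministic,
\[\Big\|\max_{m\leq n-l}\big|Y_{n,m}(\xi)-\E Y_{n,m}(\xi)\big|\Big\|_{L^2(\mathbb P)}\leq C\sum_{m<n}\vartheta^{(n-m)/2}\delta_m^{1/2}.\]
The right side is square summable in $n$, by Young's inequality. So the maximum tends to $0$ almost surely. The expectations converge by what we have already proved, and the proposition follows.
\end{proof}

\section{The limit diffusion}\label{sec8}
In this section, we prove Theorem \ref{thm1}.

Fix a countable dense set $\mathcal S\subset\bigcup_l\mathcal S_l$. Call a sequence of integers $n\to\infty$ \emph{good} for $\omega$ if, along it, \eqref{eq72} holds for all $m$ and $\xi\in\mathcal S$, and \eqref{eq73} holds for all $l$ and $\xi\in\mathcal S\cap\mathcal S_l$. Every sequence has a subsequence that is almost surely good. Under a finite range of dependence, the full sequence is almost surely good.

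The forms $Y_{n,m}$ are uniformly bounded. So along a good sequence, for every $f\in\mcF$,
\begin{equation}\label{eq81}
\lim_{m\to\infty}\lim_nY_{n,m}(f)=c\mcE(f)=\lim_{l\to\infty}\liminf_nY_{n,n-l}(f).
\end{equation}

\begin{proposition}\label{prop81}
Let $f\in\mcF\cap C(K)$. The following hold along a good sequence.

(a). There are $u_n\rightarrowtail f$, equal to $I_nf$ on the border cubes, with $\limsup\mcD_n^\omega(u_n)\leq c\mcE(f)$.

(b). If $u_n\rightarrowtail f$, then $\liminf\mcD_n^\omega(u_n)\geq c\mcE(f)$.
\end{proposition}
\begin{proof}
(a). Take $u_n=J_{n,m}f$, with $m=m(n)$ tending to infinity slowly enough.

(b). We may assume that the energies are bounded. Given $\varepsilon>0$, use \eqref{eq21} to choose a neighborhood $O$ of $K\cap\partial\square$ with $\Gamma(f)(O)<\varepsilon$. Choose $\varphi\in\mcF\cap C(K)$ with $0\leq\varphi\leq1$, equal to $0$ near $\partial\square$ and to $1$ near $K\setminus O$. Put
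\[v_n=I_nf+(I_n\varphi)(u_n-I_nf).\]
For large $n$, $v_n=I_nf$ on the border cubes. Its gradient is a convex combination of $\nabla u_n$ and $\nabla I_nf$, plus $(u_n-I_nf)\nabla I_n\varphi$. By Lemma \ref{lemma71} (a),
\[\mcD_n^\omega(v_n)^{1/2}\leq\big(\mcD_n^\omega(u_n)+C\varepsilon\big)^{1/2}+C\|u_n-I_nf\|_\infty\mcE(\varphi)^{1/2}.\]
Since $b_n(f)\to0$, we conclude that $\liminf\big(\mcD_n^\omega(u_n)-Q_n^\omega(f)\big)\geq0$.

This argument uses nothing about the medium except $\kappa$. So it applies to each of the $N^l$ blocks of size $k^{n-l}$, with $f\circ\Psi_w$ in place of $f$. Summing over the blocks gives $\liminf\mcD_n^\omega(u_n)\geq\liminf Y_{n,n-l}(f)$. Now use \eqref{eq81}.
\end{proof}

Proposition \ref{prop81} (a) and Lemma \ref{lemma71} (b) show that $c\geq C^{-1}$. Also $c\leq c_0\leq C$.

To get compactness, we use two published results. Reflected Brownian motion on $\mcP$ satisfies the parabolic Harnack inequality with time scale $r^2\vee r^{d_W}$ \cite{BB2}. This inequality is stable under bounded changes of the form \cite{BBK}. Hence, for any coefficient field on $\mcP$ with ellipticity constant $\kappa$, harmonic functions satisfy a scale invariant H\"older estimate, and the mean exit time from a ball of radius $r\geq1$ is at most $Cr^{d_W}$. The constants depend only on $K$ and $\kappa$.

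\begin{proof}[Proof of Theorem \ref{thm1}]
Until the last step, we fix $\omega$ and a good sequence.\vspace{0.2cm}

\noindent\textit{Step 1. Resolvents.} Let $G^n_\beta$ be the resolvent of $\mcD_n^\omega$ on $L^2(\mcP_n,N^{-n}dx)$. The generator is $k^{nd_W}\operatorname{div}(a\nabla\cdot)$, since $N/\rho=k^{d_W}$. Let $G_\beta$ be the resolvent of $c\mcE$ on $L^2(K,\mu)$. Fix $\beta>0$ and $\phi\in C(K)$, and put $u_n=G_\beta^nI_n\phi$. We claim that $u_n\rightarrowtail G_\beta\phi$.

The set $\mcP$ is a union of translates of $\mcP_n$. Unfold both $u_n$ and $a|_{\mcP_n}$ to $\mcP$, and call the resulting field $\tilde a$. Then $u_n$ is bounded and $|\operatorname{div}(\tilde a\nabla u_n)|\leq2\|\phi\|_\infty k^{-nd_W}$ weakly on $\mcP$. On a ball of radius $r\in[1,k^n]$, the exit time bound shows that $u_n$ differs from a harmonic function by at most $C(r/k^n)^{d_W}$. So for some $\eta>0$,
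\[|u_n(x)-u_n(y)|\leq C(|x-y|/r)^\eta+C(r/k^n)^{d_W}.\]
By the Arzel\`a--Ascoli argument, every subsequence has a further one along which $u_n\rightarrowtail u$ for some $u\in C(K)$. By Lemma \ref{lemma71} (b), $u\in\mcF$.

The function $u_n$ minimizes $\mcD_n^\omega(v)+N^{-n}\int(\beta v^2-2vI_n\phi)dx$. By Proposition \ref{prop81}, $u$ minimizes $c\mcE(v)+\int(\beta v^2-2v\phi)d\mu$ over $\mcF\cap C(K)$. Thus $u=G_\beta\phi$.\vspace{0.2cm}

\noindent\textit{Step 2. Diffusions on $K$.} Consider the diffusion of $\mcD_n^\omega$, multiplied by $k^{-n}$ so that it takes values in $\square$. By Step 1 and the Trotter--Kurtz theorem \cite[Theorem 1.6.1]{EK}, its semigroup converges uniformly to that of $c\mcE$. So the finite dimensional distributions converge, for any starting point in $K$.

Let $\phi\in C(\square)$. For $\beta$ large and then $n$ large, $\phi(k^{-n}\cdot)$ is uniformly close to $\beta G_\beta^nI_n(\phi|_K)$. The image of the latter function under the generator is bounded uniformly in $n$. This gives tightness, by \cite[Theorems 3.9.1 and 3.9.4]{EK}. Hence the laws converge to that of the diffusion of $c\mcE$ on $K$.\vspace{0.2cm}

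\noindent\textit{Step 3. Resistances.} For notational convenience take $o=1$, and let $u_n$ be the minimizer for $R_{n,1}$. Extend it to $\mcP$ by even reflections in the directions $e_2,\dots,e_d$, and in the direction $e_1$ by odd reflection about the value $j$ on $\{x_1=jk^n\}$. The extension is harmonic for $\tilde a$ on $\mcP\cap\{x_1>0\}$. The H\"older estimate on the block $k^ne_1+\mcP_n$ shows that $u_n\rightarrowtail u$ along subsequences, with $u=0$ on $F_{1,0}$ and $u=1$ on $F_{1,1}$. By Lemma \ref{lemma71} (b) and Proposition \ref{prop81} (b),
\[\liminf\rho^{-n}R_{n,1}^{-1}\geq c\mcE(u_0).\]
For the converse, apply Proposition \ref{prop81} (a) to $f=0\vee\frac{u_0-\varepsilon}{1-2\varepsilon}\wedge1$, which is constant near the two faces, and let $\varepsilon\to0$. So $\rho^nR_{n,1}\to R_K/c$.\vspace{0.2cm}

\noindent\textit{Step 4. Conclusion.} Every sequence has an almost surely good subsequence. So the limits in Steps 2 and 3 hold in probability, and they hold almost surely under a finite range of dependence. This proves (b).

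For (a), fix $j$ with $x\in[0,k^j)^d$. Until it leaves $[0,k^j)^d$, the process $k^{-n}X^\omega_{k^{nd_W}t}$ coincides with the diffusion of Step 2 at level $n+j$, rescaled by $k^j$ in space and $k^{jd_W}$ in time. The limit of the latter coincides with $X_{ct}$ up to the same exit time. Since $X$ is conservative and $c$ is bounded, the probability that $X_{ct}$ exits before a given time tends to $0$ as $j\to\infty$, uniformly in $\omega$. This proves (a), in both modes of convergence.

The assertions in (c) that $c$ is deterministic follow from Theorem \ref{thm64} and Proposition \ref{prop73}.
\end{proof}

\end{document}
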